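\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title{\bf Optimal prediction with misspecified parametric models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider (conditional) density estimation under the logarithmic loss, where the data come from an arbitrary distribution and the benchmark is the best density in a $d$-dimensional model. Sequential methods guarantee an excess risk of order $d\ln(n)/n$. Gr\"unwald and Kot{\l}owski (2011) asked whether the logarithm can be removed, and so far this was known only for a few particular models.

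We give a positive answer, with the exact constant. For smooth identifiable models with a compact convex parameter set, under a moment condition on the model alone, the minimax excess risk over \emph{all} distributions is $(1+o(1))\frac{d}{2n}$. Thus, to first order, misspecification costs nothing, although plug-in and Bayes estimators may have infinite worst-case excess risk. The optimal estimator is an improper probability-mixture aggregate of a truncated maximum likelihood estimator and small perturbations of the model. A localized version of the aggregate attains the rate $1/n$ for non-smooth models and for singular analytic models, such as finite Gaussian mixtures. Finally, for logistic regression with an arbitrary bounded design and parameter norm at most $B$, it attains the rate $\frac dn\ln(2+B^2/d)$ with a universal constant, for any number of classes. We prove a matching lower bound.
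\end{abstract}

\section{Introduction}

In predictive density estimation one has a sample and a parametric family of densities, called a \emph{model}. The aim is to construct a density that predicts a new observation almost as well as the best member of the model (the oracle). The model serves only as a benchmark. The data need not come from it, and the estimator may be improper, that is, lie outside it.

To be precise, let $Z_i=(X_i,Y_i)$, $i=1,\ldots,n$, be an i.i.d.\ sample from a distribution $\pi$ on $\mathcal X\times\mathcal Y$. Let $p_\theta(z)=p_\theta(y|x)>0$, $\theta\in\Theta\subset\R^d$, be conditional densities with respect to a $\sigma$-finite measure $\mu$ on $\mathcal Y$. Density estimation corresponds to a one-point $\mathcal X$, and classification to $\mathcal Y=\{1,\ldots,K\}$. The excess risk of an estimator $\hat p$ is
\[
\cE_n(\hat p,\pi)=\sup_{\theta\in\Theta}\E_{\pi^{\otimes n}}\E_\pi\Big[\ln\frac{p_\theta(Z)}{\hat p(Z)}\Big].
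\]
This is the difference between the expected logarithmic losses of $\hat p$ and of the oracle whenever they are finite. Given a set $\cQ$ of design distributions on $\mathcal X$, let $\Pi$ consist of \emph{all} $\pi$ whose $X$-marginal belongs to $\cQ$. In density estimation, $\Pi$ is the set of all probability measures on $\mathcal Y$.

\begin{definition}
The minimax excess risk is $\cE_n^*=\inf_{\hat p}\sup_{\pi\in\Pi}\cE_n(\hat p,\pi)$. An estimator is \emph{rate-optimal} if $\sup_{\pi\in\Pi}\cE_n(\hat p,\pi)\le c\,\cE_n^*$, and \emph{asymptotically minimax} if this holds with $c=1+o(1)$.
\end{definition}

The following procedures are the usual candidates.
\begin{enumerate}
\item Plug-in estimators $p_{\hat\theta}$, in particular the maximum likelihood estimator (MLE).
\item The Bayes predictive density for a family $\{q_u\}$ and a prior $\omega$:
\[
\bar q_n=\int q_u\,\omega_n(du),\qquad\text{where }\ \omega_n(du)\propto\prod_{i=1}^n q_u(Z_i)\,\omega(du).
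\]
\item The probability-mixture aggregate with cumulative exponential weights (CAEW), also known as the progressive mixture:
\begin{equation}\label{eq:caew}
\hat q_{CAEW}=\frac1n\sum_{i=0}^{n-1}\bar q_i .
\end{equation}
\item The sample minmax predictor (SMP): $\hat p(y|x)\propto p_{\hat\theta(x,y)}(y|x)$, where $\hat\theta(x,y)$ is a (penalized) MLE for the sample augmented by $(x,y)$.
\end{enumerate}

For a \emph{fixed} distribution $\pi$ satisfying regularity conditions the picture is classical. The excess risk of the MLE is about $\frac d{2n}$ if the model is correct. Otherwise $d$ is replaced by a trace that depends on $\pi$ and can be arbitrarily large (White, 1982). The Bayes predictive density retains the value $\frac d{2n}$ (Watanabe, 2010). These expansions are not uniform in $\pi$, and give no bound on $\cE_n^*$ (see Proposition~\ref{prop:fail}).

Uniform bounds come mainly from sequential prediction. For smooth compact models the minimax cumulative regret is $\frac d2\ln n+O(1)$, and averaging as in \eqref{eq:caew} turns this into $\cE_n^*=O(d\ln(n)/n)$ (Barron, 1987; Yang, 2000; Catoni, 2004; Juditsky et al., 2008). Gr\"unwald and Kot{\l}owski (2011) posed the problem of obtaining the order $d/n$. Forster and Warmuth (2002) had bounds of this order for some specific families. The closest work is that of Mourtada and Ga\"iffas (2022), who used the SMP to answer the question for the multinomial, Gaussian and binary logistic models, and found the exact minimax risk in the Gaussian location model. Compton et al.\ (2026) removed logarithmic factors by localizing the progressive mixture, but for correctly specified models. Feder and Polyanskiy (2021) studied the price of misspecification for the cumulative risk, and Vituri and Feder (2024) did so for the present risk when $\Pi$ is itself a learnable class. We are not aware of an $O(1/n)$ bound on $\cE^*_n$ for general models, or even for general exponential families.

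Logistic regression with $\|X\|\le1$ and $\|\theta\|\le B$ has received particular attention. Proper estimators have either a slow rate or an exponential dependence on $B$ (Hazan et al., 2014). Improper ones achieve $d\ln(Bn)/n$ (Kakade and Ng, 2004; Foster et al., 2018; van der Hoeven et al., 2023), $(d+B^2)/n$ (Mourtada and Ga\"iffas, 2022) and $d\ln(n)/n$ (Qian et al., 2024). Hence the only available way to remove $\ln n$ was to pay a polynomial price in $B$.

Our starting point is the recent work of Abramovich and Davidovitch-Servadio (2026) on multiclass aggregation. They showed that averaging class probabilities instead of scores gives a sharp oracle inequality whose remainder does not involve the curvature of the loss in the original parametrization. We use this idea with dictionaries chosen \emph{outside} the model. Since the remainder depends only on the prior weight, an estimator can be protected against polynomially many alternatives at a price of $o(1/n)$.

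For regular models this leads to $\cE_n^*=(1+o(1))\frac d{2n}$. This answers the question of Gr\"unwald and Kot{\l}owski with the best possible constant, which is the same as for a correctly specified model.

For irregular models we develop a localized aggregate, whose remainder involves only the part of the dictionary that is close to the oracle. It gives $\cE_n^*=O(1/n)$ for Lipschitz models and for analytic models, which may be non-identifiable. For logistic regression with no condition on the design distribution, it gives the optimal finite-sample rate $\frac dn\ln(2+B^2/d)$. All the bounds are in expectation, and we make no claim of computational efficiency.

Section~\ref{sec:prelim} contains the assumptions and the basic oracle inequality. Regular models are treated in Section~\ref{sec:regular}. The localized aggregate is introduced in Section~\ref{sec:local} and applied there to non-smooth and singular models. Section~\ref{sec:logistic} is devoted to logistic regression. The proofs are collected in the Appendix.

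\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Definitions}

For $\pi\in\Pi$, let $Q$ be its $X$-marginal, and let $\E_\theta$ denote the expectation when $X\sim Q$ and $Y|X\sim p_\theta$. A \emph{sub-density} is a function $q>0$ with $\int q(y|x)\,d\mu(y)\le1$ for all $x$. Normalizing a sub-density can only decrease its loss, so it suffices to construct estimators that are sub-densities. The Hellinger distance is defined by
\[
h^2(p,q)=\frac12\,\E_Q\int(\sqrt p-\sqrt q)^2d\mu .
\]
For sub-densities, $\E_Q\int\sqrt{pq}\,d\mu\le1-h^2(p,q)$. We write $\KL(\theta,\theta')=\E_\theta\ln(p_\theta/p_{\theta'})$ and recall that $\KL(\theta,\theta')\ge2h^2(p_\theta,p_{\theta'})$. The symbol $\|\cdot\|$ stands for the Euclidean or the operator norm, and $\bar p=\sup_{\theta\in\Theta}p_\theta$.

\begin{assumption}[Lipschitz model]\label{as:lip}
The set $\Theta\subset\R^d$ is compact. There exist a function $S(z)\ge1$ and constants $A,\kappa>0$ such that for all $\theta,\theta'\in\Theta$, all $z$ and all $Q\in\cQ$,
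\[
|\ln p_\theta(z)-\ln p_{\theta'}(z)|\le S(z)\|\theta-\theta'\|,\qquad
\E_Q\int\bar p\,S^{11}d\mu\le A,\qquad
h^2(p_\theta,p_{\theta'})\ge\kappa\|\theta-\theta'\|^2 .
\]
\end{assumption}

\begin{assumption}[Regular model]\label{as:reg}
Assumption~\ref{as:lip} holds, $\Theta$ is convex with nonempty interior, and $\theta\mapsto\ln p_\theta(z)$ is twice differentiable on $\Theta$. The norm and the Lipschitz constant of its Hessian are at most $S(z)$.
\end{assumption}

Neither assumption restricts the true conditional distribution of $Y$. Assumption~\ref{as:reg} holds for every minimal exponential family when $\Theta$ is a convex body in the interior of the natural parameter space. Indeed, $S$ then grows linearly in the sufficient statistic, the log-partition function is strongly convex on $\Theta$, and $\bar p$ is at most a multiple of $\sum_jp_{\theta_j}$, where the $\theta_j$ are the vertices of an interior polytope containing $\Theta$. Other examples are Student location-scale families, and logistic regression with bounded covariates and $\E_QXX^T\succeq\kappa_0\Id$ for all $Q\in\cQ$.

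Throughout, $c$ denotes universal positive constants. The constants $C$ and $n_0$ may depend on $d$, $A$, $\kappa$ and the diameter of $\Theta$, but never on $\pi$. Their values may change from line to line.

\subsection{Geometry of the logarithmic loss}

We measure risks relative to a fixed reference sub-density: $R(q)=\E_\pi\ln(q_{\rm ref}/q)$. Only differences of risks matter. In each application below, $q_{\rm ref}$ is chosen so that all the risks that appear are finite.

The loss is $1$-exp-concave as a function of the density. This gives the following inequality, which underlies Theorems 5 and 10 of Abramovich and Davidovitch-Servadio (2026) and goes back to the works on progressive mixtures cited above.

\begin{lemma}\label{lem:caew}
Let $\hat q_{CAEW}$ be the aggregate \eqref{eq:caew} of sub-densities $\{q_u\}$ with prior $\omega$, based on $m$ observations. For every $\pi$ and every probability measure $\rho$,
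\[
\E R(\hat q_{CAEW})\le\int R(q_u)\,\rho(du)+\frac{\KL(\rho\,\|\,\omega)}{m}.
\]
\end{lemma}

We will also use the fact that the normalized geometric mean of two sub-densities improves on their average risk by an amount that does not depend on the labels:
\begin{equation}\label{eq:geom}
R\Big(\frac{\sqrt{pq}}{\int\sqrt{pq}\,d\mu}\Big)=\frac{R(p)+R(q)}2+\E_Q\ln\int\sqrt{pq}\,d\mu .
\end{equation}

\section{Regular models}\label{sec:regular}

We first note that the classical estimators fail even in the simplest regular model.

\begin{proposition}\label{prop:fail}
Consider the model $N(\theta,1)$, $\theta\in[-1,1]$. For every $n$, every plug-in estimator has $\sup_\pi\cE_n(p_{\hat\theta},\pi)=\infty$. For every odd $n$, the same holds for the Bayes predictive density under any prior with support $[-1,1]$.
\end{proposition}

The construction below rests on a dichotomy. If the moments of $\pi$ that govern the MLE are close to their values under the model, the MLE behaves as if the model were correct. If one of them is not, then a small perturbation of the oracle beats the oracle by much more than $\ln(n)/n$, and the logarithm in Lemma~\ref{lem:caew} is harmless. The idea of adding perturbations of the model with a small prior weight is due to Takeuchi and Barron (1998), who used it for cumulative regret. Put
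\[
\tau=n^{1/10},\qquad\eta=n^{-2/5},\qquad n_1=\lceil n^{9/10}\rceil .
\]

\emph{Truncation.} Let $\varepsilon(x)=\int\bar p\,\I\{S>\tau\}\,d\mu$ and define the sub-densities
\[
g_\theta=\frac{p_\theta\,\I\{S\le\tau\}+\bar p\,\I\{S>\tau\}}{1+\varepsilon(x)} .
\]
By Assumption~\ref{as:lip} and Markov's inequality,
\begin{equation}\label{eq:trunc}
\ln(p_\theta/g_\theta)\le\varepsilon(x),\qquad\E_Q\,\varepsilon(X)\le An^{-11/10}.
\end{equation}
We take $q_{\rm ref}=g_{\theta_0}$ for a fixed $\theta_0\in\Theta$. The loss of $g_\theta$ is then $\ell_\theta=\I\{S\le\tau\}\ln(p_{\theta_0}/p_\theta)$, which is bounded and $\tau$-Lipschitz in $\theta$. Let $\theta^*=\theta^*(\pi)$ be a minimizer of $R(g_\theta)=\E_\pi\ell_\theta$ over $\Theta$.

\emph{Dictionary.} Let $\Psi$ be a class of test functions $\psi:\mathcal X\times\mathcal Y\to[-1,1]$. Let $\Psi_n\subset\Psi$ and $\Theta_n\subset\Theta$ be minimal $\frac1n$-nets, in the sup-norm and the Euclidean norm respectively. Define
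\[
\cD=\Big\{g_\theta\cdot\big(1\pm\eta(\psi-\bar\psi_\theta)\big):\ \theta\in\Theta_n,\ \psi\in\Psi_n\Big\},\qquad
\bar\psi_\theta(x)=\frac{\int\psi g_\theta\,d\mu}{\int g_\theta\,d\mu}.
\]

\emph{Aggregation.} Let $\tilde q$ be a preliminary estimator based on the first $n-n_1$ observations. The \emph{protected aggregate} $\hat p$ is the CAEW aggregate of $\{\tilde q\}\cup\cD$ based on the last $n_1$ observations. Its prior gives weight $1-\frac1n$ to $\tilde q$ and weight $\frac1{n|\cD|}$ to each element of $\cD$.

\begin{lemma}\label{lem:protect}
Let Assumption~\ref{as:lip} hold and let $\ln|\Psi_n|\le C\ln n$. For $n\ge n_0$ and every $\pi\in\Pi$,
\[
\cE_n(\hat p,\pi)\le\E R(\tilde q)-R(g_{\theta^*})+Cn^{-11/10}.
\]
Moreover, $\cE_n(\hat p,\pi)\le0$ unless
\begin{equation}\label{eq:close}
\sup_{\psi\in\Psi}|\E_\pi\psi-\E_{\theta^*}\psi|\le9\eta .
\end{equation}
\end{lemma}

Thus $\tilde q$ has to be analyzed only under \eqref{eq:close}. For a regular model we take $\tilde q=g_{\hat\theta}$, where $\hat\theta$ minimizes $\sum_{i\le n-n_1}\ell_\theta(Z_i)$ over $\Theta$. With $D=\max\{1,\operatorname{diam}\Theta\}$, the test functions are
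\begin{equation}\label{eq:tests}
\Psi=\Big\{\frac{\ell_\theta}{\tau D},\ \ \frac{\partial_j\partial_k\ell_\theta}{\tau},\ \ \frac{\partial_j\ell_\theta\,\partial_k\ell_\theta}{\tau^2}\ :\ \theta\in\Theta,\ 1\le j,k\le d\Big\}.
\end{equation}

\begin{theorem}\label{th:upper}
Under Assumption~\ref{as:reg}, for $n\ge n_0$ the protected aggregate satisfies
\[
\sup_{\pi\in\Pi}\cE_n(\hat p,\pi)\le\frac d{2n}+C\,\frac{(\ln n)^{3/2}}{n^{11/10}} .
\]
\end{theorem}

The constant $\frac d2$ cannot be improved even when the model is correct. This is a form of the classical local asymptotic minimax bound. We include a proof since we need it for improper estimators.

\begin{theorem}\label{th:lower}
Under Assumption~\ref{as:reg}, $\liminf_{n\to\infty}n\,\cE_n^*\ge\frac d2$.
\end{theorem}

\begin{corollary}\label{cor:main}
For every regular model, $\lim_{n\to\infty}n\,\cE_n^*=\frac d2$, and the protected aggregate is asymptotically minimax.
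\end{corollary}

\section{Non-smooth and singular models}\label{sec:local}

Without smoothness and convexity there is no quadratic expansion for the MLE, and we need another preliminary estimator. Aggregating a net of the model by Lemma~\ref{lem:caew} costs the logarithm of its size, which is of order $d\ln n$. We now show that one has to pay only for the points near the oracle. The difficulty is that under misspecification the oracle cannot, in general, be located. Identity \eqref{eq:geom} makes this unnecessary: a candidate far from the current estimator may get a small prior weight, because its geometric mean with that estimator gains just as much.

Let $\{g_u\}$ be a family of sub-densities with a prior $\omega$. A \emph{step of size $m$} transforms a sub-density $q$ into a new one $q'$ using $3m$ fresh observations. Put
\[
a_u(x)=\int\sqrt{q\,g_u}\,d\mu,\qquad f_u=\frac{\sqrt{q\,g_u}}{a_u},\qquad
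\omega_q(du)\propto\prod_{i=1}^ma_u(X_i)\,\omega(du),
\]
where $X_1,\ldots,X_m$ are the first $m$ design points. Then $q'$ is the CAEW aggregate of $\{f_u\}$ with prior $\omega_q$, based on the other $2m$ observations.

For $n\ge9$ let $m_i=\lfloor(2/3)^in/9\rfloor$, and let $J$ be the largest index with $m_J\ge1$. The \emph{localized aggregate} $\hat q_{loc}$ starts from $\int g_u\,\omega(du)$ and performs steps of sizes $m_J,m_{J-1},\ldots,m_0$. It uses $3\sum_im_i\le n$ observations.

\begin{theorem}\label{th:local}
For a probability measure $\rho$ and a benchmark value $R^\circ$, define
\begin{gather*}
\Lambda_m(\rho)=\KL(\rho\,\|\,\omega)+\int\ln\Big(\int e^{-mh^2(g_u,g_{u'})/2}\,\omega(du')\Big)\rho(du),\\
\Gamma(m)=\max\Big\{0,\ \inf_\rho\Big[m\Big(\int R(g_u)\,\rho(du)-R^\circ\Big)+\Lambda_m(\rho)\Big]\Big\}.
\end{gather*}
For every $n\ge9$ and every $\pi$ for which the risks involved are finite,
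\[
\E R(\hat q_{loc})\le R^\circ+\frac{18}n\sum_{i=0}^J\Big(\frac34\Big)^i\big(1+\Gamma(m_i)\big).
\]
\end{theorem}

For a finite dictionary $g_1,\ldots,g_M$ with the uniform prior and $R^\circ=R(g_j)$, the point mass at $j$ gives
\begin{equation}\label{eq:finite}
\Gamma(m)\le\ln\sum_{l=1}^Me^{-mh^2(g_j,g_l)/2}.
\end{equation}
This quantity replaces $\ln M$. Localized priors were introduced by Catoni (2007), and Mourtada et al.\ (2023) obtained local aggregation bounds for the squared loss. The gain from mixing with a preliminary estimator is used in the star algorithm of Audibert (2007) and by van der Hoeven et al.\ (2023).

We apply Theorem~\ref{th:local} to local empirical risk minimizers, as in the aggregation of leaders of Rakhlin et al.\ (2017). Let $N=\lfloor n/3\rfloor$, and divide $\Theta$ into closed cells by a grid of cubes with side $r=(An)^{-1/2}$. In the $l$-th nonempty cell, let $\hat\theta_l$ minimize $\sum_{i\le N}\ell_\theta(Z_i)$. Let $\tilde q$ be the localized aggregate of $\{g_{\hat\theta_l}\}$ with the uniform prior, based on the next $N$ observations. Finally, let $\hat p$ be the protected aggregate with the single test function $\tau^{-2}S^2\I\{S\le\tau\}$.

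\begin{theorem}\label{th:lip}
Under Assumption~\ref{as:lip}, for $n\ge n_0$,
\[
\sup_{\pi\in\Pi}\cE_n(\hat p,\pi)\le c\,\frac dn\,\ln\Big(2+\frac A\kappa\Big).
\]
\end{theorem}

Here $\Theta$ is an arbitrary compact set. This allows us to cover singular models, where the parameter is not identifiable and the Fisher information degenerates, by a change of parametrization. As in singular learning theory (Watanabe, 2009), the tool is the ideal generated by the differences of the densities.

\begin{theorem}\label{th:analytic}
Let $\cQ=\{Q\}$ and let $\Theta\subset\R^d$ be compact. Suppose that for every $z$ the map $\theta\mapsto p_\theta(z)$ extends holomorphically to an open set $U\subset\mathbb C^d$ containing $\Theta$, and that
\[
\E_Q\int\bar p\,S_0^{11}\,d\mu<\infty,\qquad\text{where }\ S_0(z)=\frac{\sup_{\theta\in U}|p_\theta(z)|}{\min_{\theta\in\Theta}p_\theta(z)} .
\]
Then $\sup_n n\,\cE_n^*<\infty$.
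\end{theorem}

For Gaussian location mixtures with at most $k$ components and bounded means, $S_0(y)$ grows at most exponentially in $\|y\|$, so the theorem applies. It also applies to softmax networks with $\tanh$ activations, bounded weights and bounded inputs, for which $S_0$ is bounded when $U$ is small enough.

\section{Logistic regression with an arbitrary design}\label{sec:logistic}

So far the design has been nondegenerate, and $n_0$ depended on the model. For logistic regression both restrictions can be dropped. Let $x=(x_1,\ldots,x_K)$, where $x_k\in\R^d$ and $\|x_k-x_l\|\le1$ for all $k,l$, and let
\begin{equation}\label{eq:logit}
p_\theta(k|x)=\frac{e^{\theta^Tx_k}}{\sum_{l=1}^Ke^{\theta^Tx_l}},\qquad\Theta=\{\theta\in\R^d:\|\theta\|\le B\}.
\end{equation}
Binary logistic regression is the case $K=2$, $x_2=0$. Now $\cQ$ is the set of all design distributions. We apply the localized aggregate directly to $\{p_\theta:\theta\in\R^d\}$, with the prior $\omega=N(0,s^2\Id)$, where $s^2=1+B^2/d$.

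\begin{theorem}\label{th:logupper}
For all $d,K,B$, all $n\ge9$ and every distribution $\pi$,
\[
\cE_n(\hat q_{loc},\pi)\le c\,\frac dn\,\ln\Big(2+\frac{B^2}d\Big).
\]
\end{theorem}

This removes $\ln n$ from the bound of Foster et al.\ (2018), and replaces $B^2$ in that of Mourtada and Ga\"iffas (2022) by $d\ln(2+B^2/d)$. The remaining logarithm is necessary.

\begin{theorem}\label{th:loglower}
Let $K=2$, $d\ge3$ and $d/\sqrt n\le B\le\sqrt n$. Then
\[
\cE_n^*\ge c\,\frac dn\,\ln\Big(2+\frac{B^2}d\Big).
\]
\end{theorem}

\begin{corollary}
For $n\ge9$ and $K,d,B$ as in Theorem~\ref{th:loglower}, the minimax excess risk of logistic regression is of order $\frac dn\ln(2+B^2/d)$, and the localized aggregate is rate-optimal.
\end{corollary}

For smaller $B$ the bound $B/\sqrt n$ of stochastic gradient descent is below $d/n$, and for larger $B$ the norm-free bound of Qian et al.\ (2024) is available. Theorem~\ref{th:loglower} also shows that the separation condition in Assumption~\ref{as:lip} cannot be omitted from Corollary~\ref{cor:main}. Without it, $\liminf_nn\,\cE_n^*$ grows with $B$.

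\section{Appendix}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:caew}}]
The product $\prod_{i=0}^{m-1}\bar q_i(Z_{i+1})$ telescopes to $\int\prod_{i=1}^mq_u(Z_i)\,\omega(du)$. Since $R$ is convex and $\bar q_i$ is independent of $Z_{i+1}$,
\[
m\,\E R(\hat q_{CAEW})\le\sum_{i=0}^{m-1}\E R(\bar q_i)=-\E\ln\int\prod_{i=1}^m\frac{q_u(Z_i)}{q_{\rm ref}(Z_i)}\,\omega(du).
\]
It remains to use the inequality $-\ln\int e^{-F}d\omega\le\int F\,d\rho+\KL(\rho\,\|\,\omega)$ under the expectation.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:fail}}]
Under $\pi_\pm$ let $Y=L\xi$, where $\xi\in\{-1,1\}$ and $\E_\pm\xi=\pm\frac12$. Since $\ln(p_\theta/p_0)=\theta Y-\theta^2/2$,
\[
\cE_n(p_{\hat\theta},\pi_\pm)\ge\frac L2\,\E_\pm(1\mp\hat\theta)-\frac12 .
\]
Every sample has probability at least $4^{-n}$ under both distributions. Hence the two excess risks sum to at least $4^{-n}L-1$, which tends to infinity with $L$.

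Let $T_i=\xi_1+\cdots+\xi_i$. For a prior with support $[-1,1]$ we have $\ln\int e^{\theta LT_i-i\theta^2/2}\omega(d\theta)=L|T_i|+o(L)$ as $L\to\infty$. If $n$ is odd, then $T_n\ne0$, and
\[
\ln\frac{\bar q_n(Y_{n+1})}{p_0(Y_{n+1})}=L(|T_{n+1}|-|T_n|)+o(L)=Y_{n+1}\operatorname{sign}(T_n)+o(L).
\]
The previous argument therefore applies with $\hat\theta=\operatorname{sign}(T_n)$, up to $o(L)$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:protect}}]
We may assume that $\eta\le\frac14$. Each element of $\cD$ is then positive and has the same total mass as the corresponding $g_\theta$, so it is a sub-density. By \eqref{eq:trunc},
\begin{equation}\label{eq:reduce}
\cE_n(\hat p,\pi)\le\E R(\hat p)-R(g_{\theta^*})+An^{-11/10}.
\end{equation}
Lemma~\ref{lem:caew}, applied conditionally on $\tilde q$, gives
\begin{equation}\label{eq:two}
\E R(\hat p)\le\min\Big\{\E R(\tilde q)+\frac2{nn_1},\ \ \min_{q\in\cD}R(q)+\frac{\ln(n|\cD|)}{n_1}\Big\}.
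\end{equation}
The first term of the minimum yields the first claim.

Suppose that \eqref{eq:close} fails. Then $|\E_\pi\psi-\E_{\theta^*}\psi|\ge9\eta-\frac2n$ for some $\psi\in\Psi_n$. Take $\theta\in\Theta_n$ with $\|\theta-\theta^*\|\le\frac1n$. Since $|p_\theta-p_{\theta^*}|\le\bar pS/n$, we have $|\E_\theta\psi-\E_{\theta^*}\psi|\le A/n$. Next, $g_\theta$ is proportional to the sum of $p_\theta$ and a nonnegative function of mass at most $\varepsilon(x)$. Hence $|\bar\psi_\theta(x)-\int\psi p_\theta\,d\mu|\le2\varepsilon(x)$. For $n\ge n_0$ it follows that
\[
|\E_\pi(\psi-\bar\psi_\theta)|\ge9\eta-\frac{2+A}n-2An^{-11/10}\ge8\eta .
\]
We have $|\psi-\bar\psi_\theta|\le2$, and $\ln(1+v)\ge v-v^2$ for $|v|\le\frac12$. Therefore, for one of the two signs,
\[
\E_\pi\ln\big(1\pm\eta(\psi-\bar\psi_\theta)\big)\ge8\eta^2-4\eta^2=4\eta^2 .
\]
Also $R(g_\theta)\le R(g_{\theta^*})+\tau/n\le R(g_{\theta^*})+\eta^2$. Thus $\min_{q\in\cD}R(q)\le R(g_{\theta^*})-3\eta^2$. Since $\ln(n|\cD|)\le C\ln n$, \eqref{eq:reduce} and \eqref{eq:two} imply that for $n\ge n_0$
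\[
\cE_n(\hat p,\pi)\le-3n^{-4/5}+Cn^{-9/10}\ln n+An^{-11/10}\le0 .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:upper}}]
The functions in \eqref{eq:tests} are bounded by $1$ and are $2$-Lipschitz in $\theta$, uniformly in $z$. Hence $\ln|\Psi_n|\le C\ln n$. By Lemma~\ref{lem:protect}, it suffices to bound $\E R(\hat\theta)-R(\theta^*)$ under \eqref{eq:close}, where we write $R(\theta)=R(g_\theta)$.

\medskip\noindent\textbf{Step 1. Moments of $\pi$.}
At interior points of $\Theta$, dominated differentiation gives $\E_\theta\nabla\ln p_\theta=0$ and
\[
\mathcal I(\theta):=\E_\theta\big[\nabla\ln p_\theta\,\nabla\ln p_\theta^T\big]=-\E_\theta\nabla^2\ln p_\theta .
\]
This matrix is the Hessian of $\KL(\theta,\cdot)$ at $\theta$. Since $\KL(\theta,\theta')\ge2\kappa\|\theta-\theta'\|^2$, we get $\mathcal I(\theta)\succeq4\kappa\Id$. By continuity these facts hold on all of $\Theta$. Put $\mathcal I=\mathcal I(\theta^*)$.

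Truncation has little effect under the model, as $\E_{\theta^*}[S^2\I\{S>\tau\}]\le A\tau^{-9}\le A\eta$. Hence \eqref{eq:close} implies
\begin{align}
|R(\theta)-R(\theta^*)-\KL(\theta^*,\theta)|&\le C\eta\tau\quad\text{for all }\theta\in\Theta,\label{eq:m1}\\
\|\nabla^2R(\theta^*)-\mathcal I\|&\le C\eta\tau,\label{eq:m2}\\
\big\|\E_\pi[\nabla\ell_{\theta^*}\nabla\ell_{\theta^*}^T]-\mathcal I\big\|&\le C\eta\tau^2 .\label{eq:m3}
\end{align}

\noindent\textbf{Step 2. Quadratic growth.}
We claim that for $n\ge n_0$
\begin{equation}\label{eq:growth}
R(\theta)-R(\theta^*)\ge\kappa\|\theta-\theta^*\|^2\quad\text{for all }\theta\in\Theta .
\end{equation}
Let first $\|\theta-\theta^*\|\le\kappa/\tau$. The Hessian of $R$ is $\tau$-Lipschitz, so by \eqref{eq:m2} it is at least $(3\kappa-C\eta\tau)\Id\succeq2\kappa\Id$ on the segment $[\theta^*,\theta]$. Also $\nabla R(\theta^*)^T(\theta-\theta^*)\ge0$, because $\theta^*$ is a minimizer over a convex set. Taylor's formula gives \eqref{eq:growth}. If $\|\theta-\theta^*\|>\kappa/\tau$, then by \eqref{eq:m1} the left-hand side of \eqref{eq:growth} is at least $2\kappa\|\theta-\theta^*\|^2-C\eta\tau$. This suffices, since $\eta\tau^3=n^{-1/10}\to0$.

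\medskip\noindent\textbf{Step 3. Risk of $\hat\theta$.}
Let $N=n-n_1$ and $L(\theta)=\frac1N\sum_{i\le N}\ell_\theta(Z_i)$. The entries of $\nabla\ell_\theta$ and $\nabla^2\ell_\theta$ are bounded by $\tau$ and are $\tau$-Lipschitz in $\theta$. By Hoeffding's inequality and a union bound over $\Theta_n$, the event
\[
\Omega=\Big\{\sup_{\theta\in\Theta}\big(\|\nabla(R-L)(\theta)\|+\|\nabla^2(R-L)(\theta)\|\big)\le\delta\Big\},\qquad\delta=C\tau\sqrt{\frac{\ln n}n},
\]
has probability at least $1-n^{-2}$. Put $\Delta=\hat\theta-\theta^*$ and $\xi=\nabla(R-L)(\theta^*)$. On $\Omega$, \eqref{eq:growth} and $L(\hat\theta)\le L(\theta^*)$ give
\[
\kappa\|\Delta\|^2\le(R-L)(\hat\theta)-(R-L)(\theta^*)\le\delta\|\Delta\|,
\]
so $\|\Delta\|\le\delta/\kappa$. Consequently, on the segment $[\theta^*,\hat\theta]$,
\[
\|\nabla^2L-\mathcal I\|\le\zeta:=\delta+\tau\delta/\kappa+C\eta\tau\le Cn^{-3/10}\sqrt{\ln n}.
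\]
Expand $L$ around $\hat\theta$, where $\nabla L(\hat\theta)^T(\theta^*-\hat\theta)\ge0$, and expand $R-L$ around $\theta^*$:
\begin{align*}
L(\hat\theta)-L(\theta^*)&\le-\tfrac12\Delta^T\mathcal I\Delta+\tfrac\zeta2\|\Delta\|^2,\\
(R-L)(\hat\theta)-(R-L)(\theta^*)&\le\xi^T\Delta+\tfrac\delta2\|\Delta\|^2 .
\end{align*}
Adding the two inequalities, we obtain on $\Omega$
\[
R(\hat\theta)-R(\theta^*)\le\xi^T\Delta-\tfrac12\Delta^T\mathcal I\Delta+\zeta\|\Delta\|^2\le\tfrac12\,\xi^T\mathcal I^{-1}\xi+Cn^{-11/10}(\ln n)^{3/2}.
\]
Outside $\Omega$ the left-hand side is at most $\tau D$, which contributes at most $\tau Dn^{-2}$ to the expectation. Finally, by \eqref{eq:m3},
\[
\E\,\xi^T\mathcal I^{-1}\xi=\frac{\tr\big(\mathcal I^{-1}\operatorname{Cov}_\pi(\nabla\ell_{\theta^*})\big)}N\le\frac{d+C\eta\tau^2}{n-n_1}\le\frac dn+Cn^{-11/10}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:lower}}]
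Fix $Q\in\cQ$, an interior point $\theta_0$ and $\gamma\in(0,\frac14)$. After a linear change of the parameter, $\mathcal I(\theta_0)=\Id$. Let $\phi=\nabla\ln p_{\theta_0}\,\I\{\|\nabla\ln p_{\theta_0}\|\le T\}$ and $t(\theta)=\E_\theta\phi$. By dominated convergence, $t$ is continuously differentiable with $\operatorname{div}t(\theta)=\E_\theta[\phi^T\nabla\ln p_\theta]$. Choose $T$ large, put $r=\gamma/(2T)$, and then choose a small ball $V$ around $\theta_0$, so that for all $\theta\in V$
\[
\operatorname{Cov}_\theta(\phi)\preceq(1+\gamma)\Id,\quad\operatorname{div}t(\theta)\ge(1-\gamma)d,\quad\tr\mathcal I(\theta)\le(1+\gamma)d,\quad\|t(\theta)-t(\theta_0)\|\le\frac r2 .
\]

For a conditional density $q$ let $t_q=\E_Q\int\phi q\,d\mu$, and let $\tilde t_q$ be its projection on the ball of radius $r/2$ around $t(\theta_0)$. We claim that for $\theta\in V$
\begin{equation}\label{eq:kllow}
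\E_\theta\ln\frac{p_\theta}q\ge\frac{1-4\gamma}2\,\|t(\theta)-\tilde t_q\|^2 .
\end{equation}
Let $v=t(\theta)-t_q$, which we may assume to be nonzero, and let $b=\min\{\|v\|,r\}$. Then $\|t(\theta)-\tilde t_q\|\le b$. The function $w=b\,v^T(\phi-t_q)/\|v\|$ satisfies $|w|\le\gamma$, and $q(1+w)$ is a probability density with respect to $Q\otimes\mu$. By the nonnegativity of the Kullback--Leibler divergence,
\[
\E_\theta\ln\frac{p_\theta}q\ge\E_\theta\ln(1+w)\ge\E_\theta w-\frac{\E_\theta w^2}{2(1-\gamma)} .
\]
Here $\E_\theta w=b\|v\|\in[b^2,\gamma]$, and $\E_\theta w^2\le(1+\gamma)b^2+(\E_\theta w)^2\le(1+2\gamma)\E_\theta w$. This gives \eqref{eq:kllow}.

Let $\lambda$ be a smooth prior density supported in $V$, with $J_\lambda=\int\|\nabla\lambda\|^2/\lambda<\infty$. By the multivariate van Trees inequality (Gill and Levit, 1995), every estimator $\tilde t$ satisfies
\[
\int\E_\theta\|\tilde t-t(\theta)\|^2\lambda(\theta)\,d\theta\ge\frac{\big(\int\operatorname{div}t\;\lambda\,d\theta\big)^2}{n\int\tr\mathcal I\;\lambda\,d\theta+J_\lambda}\ge\frac{(1-\gamma)^2d^2}{(1+\gamma)nd+J_\lambda}.
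\]
Apply this to $\tilde t_{\hat p}$, use \eqref{eq:kllow}, and let first $n\to\infty$ and then $\gamma\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:local}}]
Consider one step of size $m$, conditionally on $q$. Let $\alpha_u=\E_Q\ln a_u(X)$. Then
\begin{equation}\label{eq:alpha}
\alpha_u\le\ln\E_Qa_u(X)\le-h^2(q,g_u).
\end{equation}
By the definition of $\omega_q$, Jensen's inequality and \eqref{eq:alpha},
\begin{align*}
\E\KL(\rho\,\|\,\omega_q)&=\KL(\rho\,\|\,\omega)-m\int\alpha_u\,\rho(du)+\E\ln\int\prod_{i=1}^ma_{u'}(X_i)\,\omega(du')\\
&\le\KL(\rho\,\|\,\omega)-m\int\alpha_u\,\rho(du)+\ln\int e^{-mh^2(q,g_{u'})}\,\omega(du').
\end{align*}
For every $u$, the triangle inequality and \eqref{eq:alpha} give
\[
h^2(q,g_{u'})\ge\tfrac12h^2(g_u,g_{u'})-h^2(q,g_u)\ge\tfrac12h^2(g_u,g_{u'})+\alpha_u .
\]
Substitute this into the last logarithm and average over $u\sim\rho$. This yields
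\[
\E\KL(\rho\,\|\,\omega_q)\le\Lambda_m(\rho)-2m\int\alpha_u\,\rho(du).
\]
On the other hand, $R(f_u)=\frac12R(q)+\frac12R(g_u)+\alpha_u$ by \eqref{eq:geom}. When we apply Lemma~\ref{lem:caew} with $2m$ observations, the terms with $\alpha_u$ cancel:
\[
\E R(q')\le\frac12R(q)+\frac12\int R(g_u)\,\rho(du)+\frac{\Lambda_m(\rho)}{2m}.
\]
Minimizing over $\rho$,
\begin{equation}\label{eq:rec}
\E R(q')-R^\circ\le\frac12\big(R(q)-R^\circ\big)+\frac{\Gamma(m)}{2m}.
\end{equation}

The initial mixture is the CAEW aggregate with $m=1$. Since $h\le1$, we have $\KL(\rho\,\|\,\omega)\le\Lambda_1(\rho)+\frac12$, so by Lemma~\ref{lem:caew} its risk is at most $R^\circ+\Gamma(1)+\frac12$. Note that $m_J=1$. Iterating \eqref{eq:rec},
\[
\E R(\hat q_{loc})-R^\circ\le2^{-J-1}\Big(\Gamma(1)+\frac12\Big)+\sum_{i=0}^J2^{-i}\,\frac{\Gamma(m_i)}{2m_i}\le\sum_{i=0}^J2^{-i}\,\frac{1+\Gamma(m_i)}{m_i}.
\]
The theorem follows since $m_i\ge(2/3)^in/18$ for $i\le J$.
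\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:lip}}]
The ratios $g_\theta/g_{\theta_0}$ are bounded above and below, and $\int g_\theta\,d\mu\ge1/(1+\varepsilon(x))$. By induction, every sub-density $q$ in the construction has $|\ln(q/g_{\theta_0})|$ bounded by a multiple of $1+\varepsilon(x)$. Hence all the risks are finite.

By Lemma~\ref{lem:protect} we may assume \eqref{eq:close}. Put $S_\tau=S\,\I\{S\le\tau\}$. Since $A\ge1$, for $n\ge n_0$ we have $\E_\pi S_\tau^2\le A+9\eta\tau^2\le2A$.

Let $j$ be a cell containing $\theta^*$, and let $\epsilon_i$ be i.i.d.\ Rademacher variables. By symmetrization,
\[
\E R(g_{\hat\theta_j})-R(g_{\theta^*})\le2\,\E\sup_{\theta\text{ in cell }j}\frac1N\sum_{i\le N}\epsilon_i(\ell_\theta-\ell_{\theta^*})(Z_i).
\]
Given the sample, this process has sub-Gaussian increments with respect to the metric $N^{-1}\big(\sum_iS_\tau^2(Z_i)\big)^{1/2}\|\theta-\theta'\|$. The cell has diameter at most $r\sqrt d$, so its Euclidean entropy integral is at most $crd$. Dudley's inequality gives
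\begin{equation}\label{eq:leader}
\E R(g_{\hat\theta_j})-R(g_{\theta^*})\le c\,rd\sqrt{2A/N}\le c\,d/n .
\end{equation}

We now condition on the points $\hat\theta_l$ and bound \eqref{eq:finite}. We have $h^2(g_\theta,p_\theta)\le\frac12\E_Q\int|g_\theta-p_\theta|\,d\mu\le\E_Q\varepsilon$. By the triangle inequality and \eqref{eq:trunc}, for $n\ge n_0$,
\[
h^2(g_\theta,g_{\theta'})\ge\tfrac12h^2(p_\theta,p_{\theta'})-4\E_Q\varepsilon\ge\tfrac\kappa2\|\theta-\theta'\|^2-\tfrac1n .
\]
If the $l$-th cube is the shift of the $j$-th one by $r(k_1,\ldots,k_d)$, then $\|\hat\theta_l-\hat\theta_j\|^2\ge r^2\sum_i(|k_i|-1)_+^2$. Moreover, $\sum_{k\in\mathbb Z}e^{-t(|k|-1)_+^2}\le3+\sqrt{\pi/t}\le3+2/\sqrt t$ for $t>0$. Taking $t=m\kappa r^2/4$, we get for $m\le n$
\[
\Gamma(m)\le\frac12+d\ln\Big(3+4\sqrt{\frac{An}{\kappa m}}\Big).
\]
The localized aggregate uses $N$ observations, so $n/m_i\le c\,(3/2)^i$ and $\Gamma(m_i)\le c\,d\,\big(i+\ln(2+A/\kappa)\big)$. By Theorem~\ref{th:local},
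\[
\E R(\tilde q)\le\E R(g_{\hat\theta_j})+c\,\frac dn\ln\Big(2+\frac A\kappa\Big).
\]
Together with \eqref{eq:leader} and Lemma~\ref{lem:protect}, this proves the theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:analytic}}]
We use three classical facts about the ring of germs of holomorphic functions at a point $a$, with maximal ideal $\mathfrak m$ (see Gunning and Rossi, 1965, Chapter II, for the first and the third).
\begin{enumerate}
\item The ring is Noetherian.
\item (Krull) Every ideal $\mathfrak J$ equals $\bigcap_{j\ge1}(\mathfrak J+\mathfrak m^j)$.
\item (Cartan's division with bounds) Let $G_1,\ldots,G_k$ be holomorphic on a neighborhood $W$ of $a$. There exist a neighborhood $V_a$ of $a$ and a constant $C_a$ such that every bounded holomorphic $F$ on $W$, whose germ lies in the ideal generated by the $G_i$, satisfies $|F|\le C_a\sup_W|F|\cdot\sum_i|G_i|$ on $V_a$.
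\end{enumerate}

On $W=U\times U$ define $F_z(\theta,\theta')=p_\theta(z)-p_{\theta'}(z)$ and, for bounded measurable real $\psi$, $G_\psi=\E_Q\int\psi F_z\,d\mu$. Since $\sup_W|F_z|\le2S_0\bar p$ is integrable, $G_\psi$ is holomorphic and may be differentiated under the integral.

Fix $a\in\Theta\times\Theta$, and let $\mathfrak J$ be the ideal generated by the germs of all the $G_\psi$. It is generated by finitely many of them. For each $j$, the subspace $\mathfrak J+\mathfrak m^j$ is the common kernel of finitely many linear functionals $\lambda$ of the Taylor coefficients of order less than $j$. For each such $\lambda$ we have $\E_Q\int\psi\,\lambda(F_z)\,d\mu=\lambda(G_\psi)=0$ for all $\psi$. Hence $\lambda(F_z)=0$ for $(Q\otimes\mu)$-almost all $z$. By Krull's theorem, the germ of $F_z$ lies in $\mathfrak J$ for almost all $z$, and the third fact applies to it.

Cover $\Theta\times\Theta$ by finitely many neighborhoods $V_a$. Let $\psi_1,\ldots,\psi_k$ be all the functions that define the corresponding generators, and put $\varphi(\theta)=(\E_\theta\psi_1,\ldots,\E_\theta\psi_k)$. There is a constant $C_1\ge1$ such that, for $z$ outside a null set and all $\theta,\theta'\in\Theta$,
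\[
|\ln p_\theta(z)-\ln p_{\theta'}(z)|\le\frac{|F_z(\theta,\theta')|}{\min_{\vartheta\in\Theta}p_\vartheta(z)}\le C_1S_0(z)\,\|\varphi(\theta)-\varphi(\theta')\| .
\]
On the null set replace every $p_\theta$ by $\bar p$. This can only help the oracle, and the $p_\theta$ remain densities for $Q$-almost all $x$. Now $p_\theta$ depends on $\theta$ only through $\varphi(\theta)$. Since the $\psi_i$ are bounded and $\E_Q\int|p_\theta-p_{\theta'}|\,d\mu\le2\sqrt2\,h(p_\theta,p_{\theta'})$, we also have $\|\varphi(\theta)-\varphi(\theta')\|\le C_2\,h(p_\theta,p_{\theta'})$.

Thus the model, parametrized by the compact set $\varphi(\Theta)\subset\R^k$, satisfies Assumption~\ref{as:lip}, and Theorem~\ref{th:lip} applies for $n\ge n_0$. For smaller $n$, the density $\bar p/\int\bar p\,d\mu$ has excess risk at most $\ln\E_Q\int\bar p\,d\mu<\infty$.
\end{proof}

The next lemma compares a saturated quadratic form with the quadratic form itself. Its proof adapts the leverage argument of Forster and Warmuth (2002) to a tilted Poisson process.

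\begin{lemma}\label{lem:poisson}
Let $\nu$ be a finite measure on the unit ball of $\R^d$. Put $G(v)=\int(1-e^{-(v^T\xi)^2/2})\,\nu(d\xi)$ and $H_0=\Id+\int\xi\xi^T\nu(d\xi)$. Then
\[
\E_{v\sim N(0,\Id)}\,e^{-G(v)}\le2^d(\det H_0)^{-1/2}.
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:poisson}}]
Let $\{\xi_i\}$ be a Poisson process with intensity $\nu$, and let $W=\Id+\sum_i\xi_i\xi_i^T$. The formula for its Laplace functional gives $e^{-G(v)}=\E\exp(-\frac12\sum_i(v^T\xi_i)^2)$. Integrating over $v$, the quantity to be bounded equals $\mathcal Z=\E(\det W)^{-1/2}$.

Let $\tilde\E$ be the expectation under the law with density $(\det W)^{-1/2}/\mathcal Z$. Put $a(\xi)=\xi^TW^{-1}\xi\le1$. Adding a point $\xi$ multiplies $\det W$ by $1+a(\xi)$, and $\xi^T(W+\xi\xi^T)^{-1}\xi=a(\xi)/(1+a(\xi))$. The Mecke formula (Last and Penrose, 2017, Theorem 4.1) states that $\E\sum_if(\xi_i,\mathcal N)=\int\E f(\xi,\mathcal N+\delta_\xi)\,\nu(d\xi)$ for $f\ge0$, where $\mathcal N=\sum_i\delta_{\xi_i}$. Hence
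\[
d\ge\tilde\E\sum_i\xi_i^TW^{-1}\xi_i=\int\tilde\E\,\frac{a(\xi)}{(1+a(\xi))^{3/2}}\,\nu(d\xi)\ge\frac13\,\tilde\E\tr\big(W^{-1}(H_0-\Id)\big).
\]
Thus $\tilde\E\tr(W^{-1}H_0)\le4d$. By the arithmetic-geometric mean and Jensen inequalities, $\tilde\E\ln\det(W^{-1}H_0)\le d\ln4$. Therefore
\[
\frac1{\mathcal Z}=\tilde\E(\det W)^{1/2}\ge\exp\Big(\frac12\tilde\E\ln\det W\Big)\ge2^{-d}(\det H_0)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:logupper}}]
Take the uniform distribution as $q_{\rm ref}$. Since $p_\theta\ge e^{-\|\theta\|}/K$ and the prior is Gaussian, every iterate is bounded away from zero and all the risks are finite. Let $\theta^*$ minimize $R(p_\theta)$ over $\Theta$, and let $R^\circ=R(p_{\theta^*})$. By Theorem~\ref{th:local}, it suffices to show that for all $m\ge1$
\begin{equation}\label{eq:gamma}
\Gamma(m)\le d\ln s+c\,d .
\end{equation}
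Write $p_k=p_{\theta^*}(k|x)$ and $\bar x=\sum_kp_kx_k$, and put
\[
\mathcal I=\E_Q\sum_kp_k(x_k-\bar x)(x_k-\bar x)^T,\qquad H=\Id+m\mathcal I,\qquad\rho=N(\theta^*,H^{-1}).
\]

\noindent\textbf{Step 1. Risk under $\rho$.}
By \eqref{eq:logit}, $R(p_{\theta^*+v})-R^\circ$ is the sum of a linear function of $v$, which averages to zero, and of
\[
\KL(\theta^*,\theta^*+v)=\E_Q\ln\sum_kp_ke^{v^T(x_k-\bar x)} .
\]
Let $t_k=(x_k-\bar x)^TH^{-1}(x_k-\bar x)\le1$. By Jensen's inequality and $e^{t/2}\le1+t$ on $[0,1]$,
\begin{equation}\label{eq:l1}
\int R(p_\theta)\,d\rho-R^\circ=\int\KL(\theta^*,\theta)\,d\rho\le\E_Q\ln\sum_kp_ke^{t_k/2}\le\tr(H^{-1}\mathcal I)\le\frac dm .
\end{equation}
Since $H^{-1}\preceq s^2\Id$ and $\|\theta^*\|^2\le ds^2$, we also have
\begin{equation}\label{eq:l2}
\KL(\rho\,\|\,\omega)\le\frac d2+d\ln s+\frac12\ln\det H .
\end{equation}

\noindent\textbf{Step 2. The local integral.}
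We have $h^2(p_\theta,p_{\theta'})\ge\frac12h^2(p_{\theta^*},p_{\theta'})-h^2(p_{\theta^*},p_\theta)$, and $\int h^2(p_{\theta^*},p_\theta)\,d\rho\le\frac d{2m}$ by \eqref{eq:l1}. Hence
\begin{equation}\label{eq:l3}
\Lambda_m(\rho)\le\KL(\rho\,\|\,\omega)+\frac d4+\ln\int e^{-mh^2(p_{\theta^*},p_{\theta'})/4}\,\omega(d\theta').
\end{equation}
Let $\theta'=\theta^*+v$ and $u_k=\ln(p_{\theta'}(k|x)/p_k)$, so that $u_k-u_l=v^T(x_k-x_l)$. Since $(e^{u/2}-1)^2\ge\frac18\min\{1,u^2\}$,
\[
h^2(p_{\theta^*},p_{\theta'})\ge\frac1{16}\E_Q\sum_kp_k\min\{1,u_k^2\}\ge\frac1{64}\E_Q\sum_{k,l}p_kp_l\min\{1,(u_k-u_l)^2\}.
\]
Let $\nu$ be $\frac m{256}$ times the law of $x_k-x_l$, where $x\sim Q$ and $k,l$ are drawn independently from $p_{\theta^*}(\cdot|x)$. In the notation of Lemma~\ref{lem:poisson}, we obtain $mh^2(p_{\theta^*},p_{\theta'})/4\ge G(v)$ and $H_0=\Id+\frac m{128}\mathcal I\succeq\frac1{128}H$.

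Since $\|\theta^*+v\|^2\ge\frac12\|v\|^2-ds^2$, the density of $\omega$ at $\theta^*+v$ is at most $(2e)^{d/2}$ times the density of $N(0,2s^2\Id)$ at $v$. The function $G$ is nondecreasing along rays from the origin and $2s^2\ge1$. Replacing $N(0,2s^2\Id)$ by $N(0,\Id)$ can therefore only increase the integral of $e^{-G}$. By Lemma~\ref{lem:poisson}, the logarithm in \eqref{eq:l3} is at most $c\,d-\frac12\ln\det H$. The determinant cancels with that in \eqref{eq:l2}, and \eqref{eq:gamma} follows from \eqref{eq:l1}--\eqref{eq:l3}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{th:loglower}}]
We take $x_2=0$ and identify $x$ with $x_1$. The conditions imply $d\le n$.

\medskip\noindent\textbf{Case 1.} $B^2/d<4^6$. It suffices to obtain the standard bound $cd/n$. Let $X$ be uniform on the canonical basis, and let $Y|X\sim p_\theta$ with $\theta\in\{-t,t\}^d$ and $t=\frac12\sqrt{d/n}$. Then $\|\theta\|\le B$. If two parameters differ in one coordinate, the divergence between the laws of the samples is $\frac nd\,t\tanh(t/2)\le\frac18$, while the class probabilities at that basis vector differ by $\tanh(t/2)\ge t/3$. By Pinsker's inequality, the excess risk is at least $\frac2d\sum_i\E(\hat p(1|e_i)-p_\theta(1|e_i))^2$. Assouad's lemma (Tsybakov, 2009, Theorem 2.12) gives $\cE_n^*\ge ct^2$.

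\medskip\noindent\textbf{Case 2.} $B^2/d\ge4^6$. Let $b=\lfloor d/3\rfloor$, $\beta=B/\sqrt b$ and $N=\lfloor(B^2/d)^{1/6}\rfloor\ge4$. Then $\beta\ge N^3$ and $bN\le B^2\le n$. In each of $b$ orthogonal three-dimensional blocks define, for $j=1,\ldots,N$,
\[
x^{(j)}=\frac1{\sqrt2}(\cos j\alpha,\ \sin j\alpha,\ 1),\qquad
\theta^{(j)}=\frac\beta{\sqrt2}\Big(\cos j\alpha,\ \sin j\alpha,\ -\frac{1+\cos\alpha}2\Big),\qquad\alpha=\frac{2\pi}N .
\]
Since $1-\cos\alpha\ge8/N^2$, the inner product of $\theta^{(j)}$ and $x^{(l)}$ is at least $2N$ if $l=j$, and at most $-2N$ otherwise.

Give mass $\frac1{2n}$ to each of these $bN$ design points. Put the remaining mass at the origin with a uniformly distributed label, so that no estimator beats the model there. In each block choose one index independently and uniformly at random. Its point gets label $1$, and the other points of the block get label $2$. The concatenation of the corresponding vectors $\theta^{(j)}$ has norm at most $B$, and each block contributes at most $\frac N{2n}e^{-2N}$ to its expected loss.

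Fix a block, and let $M$ be the number of its points that are absent from the sample. Then $\E M=N(1-\frac1{2n})^n\ge N/2$. Given the design, the chosen point is absent with probability $M/N$. In that case its posterior distribution is uniform on the $M$ absent points, and the label of each of them has posterior entropy at least $\frac1M\ln M$. Hence, on average over the chosen indices, the block contributes to the expected loss of any estimator at least
\[
\frac1{2n}\,\E\Big[\frac MN\ln M\Big]\ge\frac1{4n}\ln\frac N2,
\]
where we used Jensen's inequality. Since $Ne^{-2N}\le\frac14\ln(N/2)$ for $N\ge4$, summing over the blocks gives
\[
\cE_n^*\ge\frac b{8n}\ln\frac N2\ge c\,\frac dn\ln\Big(2+\frac{B^2}d\Big).\qedhere
\]
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Abramovich, F. and Davidovitch-Servadio, O. (2026). Optimal aggregation in multiclass classification. arXiv preprint.
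\item Audibert, J.-Y. (2007). Progressive mixture rules are deviation suboptimal. \emph{NeurIPS}.
\item Barron, A. R. (1987). Are Bayes rules consistent in information? In \emph{Open Problems in Communication and Computation}. Springer.
\item Catoni, O. (2004). \emph{Statistical Learning Theory and Stochastic Optimization}. Springer.
\item Catoni, O. (2007). \emph{PAC-Bayesian Supervised Classification}. IMS.
\item Compton, S., Lugosi, G., Mourtada, J., Qian, J. and Zhivotovskiy, N. (2026). Ratio covers of convex sets and optimal mixture density estimation. arXiv:2602.16142.
\item Feder, M. and Polyanskiy, Y. (2021). Sequential prediction under log-loss and misspecification. \emph{COLT}.
\item Forster, J. and Warmuth, M. K. (2002). Relative expected instantaneous loss bounds. \emph{Journal of Computer and System Sciences} 64.
\item Foster, D. J., Kale, S., Luo, H., Mohri, M. and Sridharan, K. (2018). Logistic regression: the importance of being improper. \emph{COLT}.
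\item Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1.
\item Gr\"unwald, P. and Kot{\l}owski, W. (2011). Bounds on individual risk for log-loss predictors. \emph{COLT}, open problem.
\item Gunning, R. C. and Rossi, H. (1965). \emph{Analytic Functions of Several Complex Variables}. Prentice-Hall.
\item Hazan, E., Koren, T. and Levy, K. Y. (2014). Logistic regression: tight bounds for stochastic and online optimization. \emph{COLT}.
\item van der Hoeven, D., Zhivotovskiy, N. and Cesa-Bianchi, N. (2023). High-probability risk bounds via sequential predictors. arXiv:2308.07588.
\item Juditsky, A., Rigollet, P. and Tsybakov, A. B. (2008). Learning by mirror averaging. \emph{Annals of Statistics} 36.
\item Kakade, S. M. and Ng, A. Y. (2004). Online bounds for Bayesian algorithms. \emph{NeurIPS}.
\item Last, G. and Penrose, M. (2017). \emph{Lectures on the Poisson Process}. Cambridge University Press.
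\item Mourtada, J. and Ga\"iffas, S. (2022). An improper estimator with optimal excess risk in misspecified density estimation and logistic regression. \emph{Journal of Machine Learning Research} 23.
\item Mourtada, J., Va\v{s}kevi\v{c}ius, T. and Zhivotovskiy, N. (2023). Local risk bounds for statistical aggregation. \emph{COLT}.
\item Qian, J., Rakhlin, A. and Zhivotovskiy, N. (2024). Refined risk bounds for unbounded losses via transductive priors. arXiv:2410.21621.
\item Rakhlin, A., Sridharan, K. and Tsybakov, A. B. (2017). Empirical entropy, minimax regret and minimax risk. \emph{Bernoulli} 23.
\item Takeuchi, J. and Barron, A. R. (1998). Asymptotically minimax regret by Bayes mixtures. \emph{IEEE International Symposium on Information Theory}.
\item Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.
\item Vituri, S. and Feder, M. (2024). Universal batch learning under the misspecification setting. arXiv preprint.
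\item Watanabe, S. (2009). \emph{Algebraic Geometry and Statistical Learning Theory}. Cambridge University Press.
\item Watanabe, S. (2010). Equations of states in statistical learning for an unrealizable and regular case. \emph{IEICE Transactions on Fundamentals} E93-A.
\item White, H. (1982). Maximum likelihood estimation of misspecified models. \emph{Econometrica} 50.
\item Yang, Y. (2000). Mixing strategies for density estimation. \emph{Annals of Statistics} 28.
\end{list}

\end{document}
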